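\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\db}{\overline\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}

\title[Uniformization]{Uniformization under nonnegative orthogonal bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a complete K\"ahler manifold with nonnegative orthogonal bisectional curvature, nonnegative Ricci curvature and maximal volume growth is biholomorphic to $\C^n$, by functions which generate the ring of holomorphic functions of polynomial growth. This extends a theorem of G. Liu and answers a question of Lee and Tam.
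\end{abstract}
\maketitle

\section{\bf{Introduction}}

Yau's uniformization conjecture \cite{Y} predicts that a complete noncompact K\"ahler manifold with positive bisectional curvature is biholomorphic to $\C^n$. After the work of Mok-Siu-Yau \cite{MSY} and Mok \cite{Mo}, Chau and Tam \cite{CT} settled the case of bounded nonnegative bisectional curvature and maximal volume growth. Liu \cite{L3} removed the curvature bound, and showed that the coordinates can be chosen to have polynomial growth. Another proof of the biholomorphism is in \cite{LT1}. A recent preprint of OpenAI \cite{O} gives a proof of the conjecture itself, with strictly positive bisectional curvature and no volume assumption.

Here we keep the volume assumption of \cite{L3} and weaken the curvature assumption.

\begin{definition}
A K\"ahler manifold has nonnegative orthogonal bisectional curvature ($OB\geq 0$) if $R(X,\overline X,Y,\overline Y)\geq 0$ for all $X,Y\in T^{1,0}M$ with $\langle X,\overline Y\rangle=0$.
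\end{definition}

Nonnegative bisectional curvature implies $OB\geq0$ and $\Ric\geq0$. The converse is false, even with maximal volume growth \cite{NZ}\cite{LT2}. Lee and Tam (\cite{LT2}, corollary 1.1) proved that if $OB\geq0$, $\Ric\geq 0$ and the volume growth is maximal, then $M$ is biholomorphic to a pseudoconvex domain in $\C^n$ which is homeomorphic to $\mathbb{R}^{2n}$, and $M$ carries a nonconstant holomorphic function of polynomial growth. They asked whether $M$ is biholomorphic to $\C^n$. We show that it is, and we determine all holomorphic functions of polynomial growth.

Fix $p\in M$ and let $r=d(p,\cdot)$. The asymptotic volume ratio $\nu$ is the limit, as $R\to\infty$, of $vol(B(p,R))$ divided by the volume of the ball of radius $R$ in $\C^n$. Maximal volume growth means $\nu>0$. For a holomorphic function $f$ on $M$, put
$$\deg f=\limsup_{R\to\infty}\frac{\log\sup_{B(p,R)}|f|}{\log R}.$$
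Let $\OO_d(M)=\{f:\deg f\leq d\}$ and $\OO_P(M)=\bigcup_d\OO_d(M)$.

\begin{theorem}\label{thm1}
Let $M^n$, $n\geq2$, be a complete noncompact K\"ahler manifold with $OB\geq0$, $\Ric\geq0$ and maximal volume growth. Then there are holomorphic functions $f_1,\dots,f_n$, of finite degrees $1\leq d_1\leq\dots\leq d_n$, with the following properties.
\begin{enumerate}
\item $(f_1,\dots,f_n):M\to\C^n$ is a biholomorphism.
\item For every $d\geq0$, the monomials $f_1^{m_1}\cdots f_n^{m_n}$ with $\sum m_jd_j\leq d$ form a basis of $\OO_d(M)$. In particular, $\OO_P(M)=\C[f_1,\dots,f_n]$.
\item $\nu=(d_1\cdots d_n)^{-1}$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor1}
For such $M$, $\dim\OO_d(M)\leq\dim\OO_d(\C^n)$ for all $d\geq 0$. If equality holds for some integer $d\geq1$, then $M$ is holomorphically isometric to $\C^n$.
\end{cor}

\begin{remark}
For nonnegative bisectional curvature, the biholomorphism and the equality $\OO_P(M)=\C[f_1,\dots,f_n]$ are due to Liu \cite{L3}, and the relation between degrees and $\nu$ is due to Y. Shi \cite{Sh}. The dimension estimate was known under nonnegative bisectional curvature \cite{N}\cite{CFYZ}, and under nonnegative holomorphic sectional curvature \cite{L1}. Neither condition follows from our hypotheses. For instance, if $\frac12\leq\tau<1$, the metric $\ddb(1+|z|^2)^\tau$ satisfies our hypotheses, yet it has a negative holomorphic sectional curvature at every point outside a compact set (see section 2). Theorem \ref{thm1} does not contain the theorem of \cite{O}, is not contained in it, and does not use it.
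\end{remark}

The argument of \cite{L3} depends on the three circle theorem, and on solving $\db$ on the tangent bundle, which needs Griffiths semipositivity. Both tools are lost here. Indeed, the three circle theorem is equivalent to nonnegative holomorphic sectional curvature \cite{L1}. Our substitute is the following result.

\begin{theorem}\label{thm2}
Under the hypotheses of theorem \ref{thm1}, there is a smooth strictly plurisubharmonic function $\Psi$ on $M$ such that
$$\Psi=\lambda(\log r^2)+o(1)\quad\text{as } r\to\infty,$$
where $\lambda$ is an increasing convex function whose slope tends to $1$.
\end{theorem}

Let us describe the main point. At each scale $2^k$ one can approximate $r^2$ by a function $h$ with constant Laplacian. Ricci curvature makes the errors $|\omega-\ddb h|$ square summable in $k$; estimates of this kind come from Cheeger-Colding theory \cite{CC}\cite{CJN}. Gluing the functions $\log h$ requires the errors to be summable. We obtain this from $OB\geq 0$ by an integral identity (proposition \ref{prop3}).

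Given $\Psi$, we lift homogeneous functions from the blow-down limits to $M$ by $L^2$ estimates, in the spirit of \cite{L2}\cite{L3}\cite{DS}. We then count dimensions by the growth of a determinant, a device familiar from the theory of harmonic functions \cite{CM}\cite{Li}. The K\"ahler-Ricci flow of Lee and Tam is used only to obtain one holomorphic chart at each scale.

\begin{remark}
For the biholomorphism alone, another possible approach is to combine that flow with the theorem of Bera and Verma \cite{BV} on non-autonomous basins. We do not use it, as it gives no control of the growth of the coordinates.
\end{remark}

Section 2 collects the known results we need. Theorem \ref{thm2} is proved in section 3. Section 4 compares $\OO_P(M)$ with the blow-down limits, and section 5 contains the proof of theorem \ref{thm1}.

\section{\bf{Preliminaries}}

From now on $M$ is connected and satisfies the hypotheses of theorem \ref{thm1}. We write
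$$\omega=\sqrt{-1}g_{j\bar k}dz^j\wedge d\bar z^k,\quad dV=\frac{\omega^n}{n!},\quad \Delta u=g^{j\bar k}u_{j\bar k},\quad |\partial u|^2=g^{j\bar k}u_ju_{\bar k}.$$
Distances are normalized so that $r=|z|$ for $\beta=\sqrt{-1}\sum dz^j\wedge d\bar z^j$. Thus $\rho=r^2$ satisfies $|\partial\rho|^2=\rho$ almost everywhere, and $\Delta\rho\leq n$ as a distribution. Let $\BB$ be the unit ball of $\C^n$.

To \emph{work at scale $R$} means to replace $g$ by $R^{-2}g$. The hypotheses and $\nu$ are unchanged. The constants $C$, $c>0$ may vary from line to line and never depend on the scale.

If $\Delta u$ is constant and $X=\nabla^{1,0}u$, the Bochner formula reads
\begin{equation}\label{bochner}
\Delta|\partial u|^2=|u_{j\bar k}|^2+|u_{jk}|^2+\Ric(X,\overline X).
\end{equation}

\begin{lemma}\label{lm1}
Work at any scale. Let $B=B(p,s)$ and $B'=B(p,s')$ with $s<s'$, and allow $C$ to depend on $s,s'$.
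\begin{enumerate}
\item If $v$ is subharmonic on $B'$, then $\sup_Bv\leq C\int_{B'}|v|$.
\item If $E$ is a closed real $(1,1)$-form with $\operatorname{tr}_\omega E=0$, then $|E|^2$ is subharmonic.
\item If $\Delta u=b$ is constant on $B'$, then $\sup_B(|u|+|\nabla u|)\leq C(|b|+\int_{B'}|u|)$.
\item If $u$ is harmonic on $B'$, then $\int_B\Delta|\partial u|^2+\sup_B|\ddb u|^2\leq C(\int_{B'}|u|)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is the mean value inequality \cite{LS}. In (2), $E$ is harmonic by the K\"ahler identities. The curvature term in its Bochner formula is a positive multiple of $\sum R_{j\bar jk\bar k}(e_j-e_k)^2$, where the $e_j$ are the eigenvalues of $E$ \cite{BG}. This is nonnegative as $OB\geq0$. For (3), apply the mean value inequality and the Cheng-Yau gradient estimate to the harmonic function $u-b|z|^2$ on $B'\times\C$. For (4), integrate (\ref{bochner}) against a cutoff function with bounded Laplacian (\cite{CC}, theorem 6.33), and use (1)--(3).
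\end{proof}

We use H\"ormander's estimate in the following form (\cite{D}, chapter VIII, applied to $K_M^{-1}$).

\begin{prop}\label{prop1}
Let $M$ be a complete K\"ahler manifold with $\Ric\geq0$, and let $\Theta$ be smooth and strictly plurisubharmonic. If $\gamma$ is a smooth, compactly supported, $\db$-closed $(0,1)$-form, then there is a smooth $v$ with $\db v=\gamma$ and
$$\int_M|v|^2e^{-\Theta}dV\leq\int_M|\gamma|^2_{\ddb\Theta}\,e^{-\Theta}dV.$$
\end{prop}

The next result is theorem 1.2 (II) of \cite{LT2}.

\begin{prop}[Lee-Tam]\label{prop2}
Let $(M^n,g)$ be a complete noncompact K\"ahler manifold with $\Ric\geq-1$, $OB\geq-1$ and $vol(B(x,1))\geq v>0$ for all $x$. There are $a,T,L>0$, depending only on $n,v$, and a complete K\"ahler-Ricci flow $g(t)$ on $M\times[0,T]$ with $g(0)=g$, such that for $t>0$,
$$\Ric(g(t))\geq-L,\qquad |Rm(g(t))|\leq a/t,\qquad \operatorname{inj}_{g(t)}\geq\sqrt{t/a}.$$
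\end{prop}

\begin{lemma}\label{lm2}
There are $A\geq1$ and $\alpha\in(0,1]$ such that for every $R>0$ there is an injective holomorphic map $\varphi_R:\BB\to M$ with $\varphi_R(0)=p$ and
\begin{equation}\label{chart}
\varphi_R^*\omega\geq A^{-2}R^2\beta,\qquad d(\varphi_R(z),\varphi_R(z'))\leq R|z-z'|^\alpha .
\end{equation}
Consequently, for $z\in\BB$ and $0<s<1$,
\begin{equation}\label{chart2}
A^{-1}R|z|\leq r(\varphi_R(z))\leq R|z|^\alpha,\qquad B(p,sR/A)\subset\varphi_R(s\BB).
\end{equation}
\end{lemma}
\begin{proof}
By volume comparison, proposition \ref{prop2} applies to $R^{-2}g$ with constants independent of $R$. By Shi's derivative estimates, $g(T)$ has uniformly bounded geometry. So there is an injective holomorphic map $\varphi:\BB\to M$ with $\varphi(0)=p$ and $c\beta\leq\varphi^*\omega(T)\leq C\beta$ (\cite{TY}, proposition 1.2; see also \cite{CT}). The lower Ricci bound gives $\omega(0)\geq c\,\omega(T)$.

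The H\"older bound is obtained as in \cite{ST}. Since $|Rm|\leq a/t$, we have $g(t)\leq(T/t)^bg(T)$ with $b=b(n,a)$. We also have the Hamilton-Perelman estimate $d_{g(0)}\leq d_{g(t)}+C\sqrt t$. Therefore
$$d_{g(0)}(\varphi(z),\varphi(z'))\leq Ct^{-b/2}|z-z'|+C\sqrt t.$$
Choose $t=T(|z-z'|/2)^{2\alpha}$, where $\alpha=1/(b+1)$. The right side becomes $C|z-z'|^\alpha$. Scaling back and replacing $R$ by a fixed multiple, we get (\ref{chart}). Finally, a path which starts at $p$ and leaves $\varphi_R(s\BB)$ has length at least $sR/A$. This gives (\ref{chart2}).
\end{proof}

At scale $R$, the eigenvalues of $\varphi_R^*\omega$ with respect to $\beta$ are at least $A^{-2}$. So the largest one is at most $C$ times their product. It follows that, in the chart,
\begin{equation}\label{compare}
dV_\beta\leq C\,dV,\qquad |\gamma|_\beta^2\,dV_\beta\leq C|\gamma|^2dV,\qquad |E|_\beta\,dV_\beta\leq C|E|\,dV
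\end{equation}
for any $1$-form $\gamma$, scalar or vector valued, and any $(1,1)$-form $E$.

We also need a standard form of the $\partial\db$-lemma.

\begin{lemma}\label{lm3}
Let $E$ be a smooth closed real $(1,1)$-form on $\BB$. There is a smooth real function $\psi$ on $\frac12\BB$ with $\ddb\psi=E$ and $\|\psi\|_{L^1}\leq C\|E\|_{L^1(\BB)}$, in the Euclidean norms.
\end{lemma}
\begin{proof}
Let $v$ be the Newtonian potential of the restriction of $\operatorname{tr}_\beta E$ to $\frac78\BB$. Then $\|v\|_{L^1(\BB)}\leq C\|E\|_{L^1}$. On $\frac78\BB$, the form $E-\ddb v$ is closed and trace free, so its coefficients are harmonic. By the mean value property with a smooth radial kernel, each of its $C^k$ norms on $\frac34\BB$ is at most $C_k\|E\|_{L^1}$. Now apply the Poincar\'e and Dolbeault lemmas to this form.
\end{proof}

We end this section with the example from the introduction. Let $\omega=\ddb(1+|z|^2)^\tau$ with $\frac12\leq\tau<1$. This metric is complete and $\nu=\tau^n$. In a unitary frame with $e_1$ radial, the curvature is determined by $K_1=R_{1\bar11\bar1}$, $K_2=R_{1\bar12\bar2}$ and $K_3=R_{2\bar22\bar2}$. Put $y=(1+|z|^2)/(1+\tau|z|^2)\in[1,1/\tau)$. The formulas of \cite{WZ} give, up to a common positive factor,
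$$K_1=\frac{(1-\tau y)(2-\tau-\tau y^2)}{1-\tau},\qquad K_2=1-\tau y,\qquad K_3=2(1-\tau).$$
So $0<K_2<K_3$ and $K_1>-K_2$, while $K_1<0$ for large $|z|$. The Ricci eigenvalues $K_1+(n-1)K_2$ and $K_2+\frac n2K_3$ are positive. For orthonormal $X,Y$, the numbers $s=|X^1|^2$ and $t=|Y^1|^2$ satisfy $s+t\leq1$, and
$$R(X,\overline X,Y,\overline Y)=\tfrac12K_3(1-s-t)+K_2(s+t-4st)+(K_1+K_3)st\geq0.$$

\section{\bf{Construction of the plurisubharmonic exhaustion}}

Let $\mu$ be the nonnegative measure $(n-\Delta\rho)dV$. If $\chi$ is Lipschitz and vanishes for large arguments, then $\int\chi(\rho)d\mu=\int(n\chi(\rho)+\rho\chi'(\rho))dV$. Take $\chi(t)=((1+t)^{-n}-\epsilon)_+$ and let $\epsilon\to0$. We find
\begin{equation}\label{finite}
\int_M(1+\rho)^{-n}d\mu\leq n\int_M(1+\rho)^{-n-1}dV<\infty.
\end{equation}
Put $\kappa(R)=R^{-2n}\mu(B(p,8R))$. By (\ref{finite}), $\kappa(R)\to0$ as $R\to\infty$, and $\kappa$ is summable along every increasing geometric sequence.

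Since $n\geq2$ and $\nu>0$, the minimal Green function of $\Delta$ satisfies $0<G\leq Cd^{2-2n}$ and $|\nabla G|\leq Cd^{1-2n}$, by \cite{LY} and the gradient estimate. Define
$$w_R=\int_{B(p,8R)}G(\cdot,y)\,d\mu(y),\qquad h_R=\rho-w_R .$$
On $B(p,8R)$ we have $\Delta h_R=n$, so $h_R$ is smooth there. Hence the closed form $E_R=\omega-\ddb h_R$ is trace free. For any function $u$, write
$$q_u=|\partial u|^2-u.$$
When working at scale $R$, we drop the index $R$ and write $\kappa=\kappa(R)$. The symbol $o(1)$ refers to $R\to\infty$.

\begin{lemma}\label{lm4}
Work at a large scale $R$. Then $\int_{B(p,8)}|w|\leq C\kappa$, and on $B(p,4)$,
$$h=\rho+o(1),\quad|\nabla h|\leq C,\quad q_h\leq C\kappa,\quad|E|^2\leq C\kappa,\quad\int_{B(p,4)}(|q_h|+\Delta q_h)\leq C\kappa.$$
\end{lemma}
\begin{proof}
The bounds on $G$ give $\int_{B(p,8)}(|w|+|\nabla w|)\leq C\kappa$. By lemma \ref{lm1} (3), $|h|+|\nabla h|\leq C$ on $B(p,7)$. So $w$ has bounded gradient and small $L^1$ norm there. As the balls are noncollapsed, $w=o(1)$ on $B(p,6)$. Since $q_\rho=0$, we have $|q_h|\leq C(|w|+|\nabla w|)$, and so $\int_{B(p,6)}|q_h|\leq C\kappa$. By (\ref{bochner}),
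\begin{equation}\label{qh}
\Delta q_h=|E|^2+|h_{jk}|^2+\Ric(\nabla^{1,0}h,\overline{\nabla^{1,0}h})\geq0.
\end{equation}
Integration against a cutoff function gives $\int_{B(p,5)}\Delta q_h\leq C\kappa$. The bounds on $q_h$ and $|E|^2$ now follow from lemma \ref{lm1} (1) and (2).
\end{proof}

So far $|E|$ is only bounded by $C\sqrt\kappa$. The next estimate is linear in $\kappa$, and it is the key to the paper.

\begin{prop}\label{prop3}
There is $\theta\in(0,\frac18]$ such that, at every large scale $R$,
$$\sup_{B(p,\theta)}|E|\leq\frac14\sup_{B(p,1)}|E|+C\kappa.$$
\end{prop}
\begin{proof}
Let $a=\sup_{B(p,1)}|E|$. Then $a^2\leq C\kappa$, and we may assume $a\leq\frac12$. We first correct $h$ to a K\"ahler potential.

Identify $\BB$ with its image under $\varphi_R$, which lies in $B(p,1)$. By (\ref{compare}) and lemma \ref{lm3}, there is $\psi$ on $\frac12\BB$ with $\ddb\psi=E$ and $\int|\psi|dV_\beta\leq Ca$. The functions $\pm\psi+2ah$ are plurisubharmonic, because $\ddb h\geq\frac12\omega$. The Euclidean submean inequality then gives $|\psi|\leq Ca$ on $\frac14\BB$.

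Put $s=1/(32A)$, so that $B(p,8s)\subset\frac14\BB$, and let $U=B(p,4s)$. Since $\Delta\psi=0$, lemma \ref{lm1} gives
\begin{equation}\label{psi}
\sup_U(|\psi|+|\nabla\psi|)\leq Ca,\qquad\int_U\Delta|\partial\psi|^2\leq Ca^2.
\end{equation}
The function $\Phi=h+\psi$ satisfies $\ddb\Phi=\omega$ and $\Phi=\rho+o(1)$ on $U$. In particular, $\{\Phi\leq9s^2\}\cap U$ is compact. All integrals below are taken over $U$.

Let $X=\nabla^{1,0}\Phi$, $Y=X+\overline X$ and $q=q_\Phi$. Expanding $|\partial\Phi|^2$, we get
\begin{equation}\label{qpsi}
q=q_h+(Y\psi-\psi)-|\partial\psi|^2.
\end{equation}
Since $\Phi_{j\bar k}=g_{j\bar k}$ is parallel, commuting derivatives gives, in a unitary frame,
\begin{equation}\label{hessq}
q_{j\bar k}=\Phi_{jl}\overline{\Phi_{kl}}+R_{j\bar kl\bar m}X^l\overline{X^m}.
\end{equation}
For a function $v$, define
$$Lv=|X|^2\Delta v-v_{j\bar k}X^j\overline{X^k}.$$
This is $|X|^2$ times the trace of $v_{j\bar k}$ over the orthogonal complement of $X$. So (\ref{hessq}) and our two curvature assumptions give
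\begin{equation}\label{signs}
\Delta q=|\Phi_{jk}|^2+\Ric(X,\overline X)\geq0,\qquad Lq\geq0.
\end{equation}

Let $\chi$ be a $C^2$ function which vanishes on $[9s^2,\infty)$. We write $\chi,\chi',\chi''$ also for their compositions with $\Phi$. Consider the symmetric bilinear form
$$\mathcal B(u,v)=\frac1{(n-2)!}\int\chi\,\ddb u\wedge\ddb v\wedge\omega^{n-2}.$$
We have $\ddb\chi=\chi'\omega+\chi''\sqrt{-1}\partial\Phi\wedge\db\Phi$. Two integrations by parts yield
\begin{equation}\label{parts}
\mathcal B(u,v)=\int u\,\big((n-1)\chi'\Delta v+\chi''Lv\big)\,dV.
\end{equation}

\begin{claim}\label{cl1}
$\int_U\Delta q\leq C\kappa$ and $\int_{\{\Phi\leq4s^2\}}Lq\leq C\kappa$.
\end{claim}
\begin{proof}
As $\Ric\geq0$, comparing (\ref{signs}) with (\ref{qh}) and (\ref{bochner}) shows that $\Delta q\leq2\Delta q_h+2\Delta|\partial\psi|^2$. The first bound follows from lemma \ref{lm4} and (\ref{psi}). For the second, take $u=1$, $v=q$ and $\chi(t)=(9s^2-t)_+^4$ in (\ref{parts}). This gives $\int\chi''Lq=(n-1)\int|\chi'|\Delta q\leq C\kappa$. Now use $Lq\geq0$.
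\end{proof}

From now on fix a smooth $\chi\geq0$ with $\chi(t)=1$ for $t\leq s^2$ and $\chi(t)=0$ for $t\geq4s^2$. We evaluate $\mathcal B(Y\psi-\psi,\psi)$ in two ways.

\begin{claim}\label{cl2}
$|\mathcal B(Y\psi-\psi,\psi)|\leq Ca\kappa$.
\end{claim}
\begin{proof}
By (\ref{parts}), (\ref{psi}), (\ref{signs}) and claim \ref{cl1}, $|\mathcal B(\psi,q)|\leq Ca\kappa$. On the other hand, $\Delta\psi=0$ and $|L\psi|\leq Ca$. So (\ref{parts}) gives $|\mathcal B(u,\psi)|\leq Ca\int|u|$ for every $u$. Apply this to $u=q_h-|\partial\psi|^2$, for which $\int|u|\leq C(\kappa+a^2)\leq C\kappa$. The claim follows from (\ref{qpsi}) and the symmetry of $\mathcal B$.
\end{proof}

\begin{claim}\label{cl3}
$\mathcal B(Y\psi-\psi,\psi)=\int\big((n-1)\chi+\chi'|X|^2\big)|E|^2dV+O(a^2\sqrt\kappa)$.
\end{claim}
\begin{proof}
Since $E$ is trace free, $E^2\wedge\omega^{n-2}=-(n-2)!\,|E|^2dV$. Thus $\mathcal B(\psi,\psi)=-\int\chi|E|^2$.

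Let $d^c=\frac{\sqrt{-1}}2(\db-\partial)$, so that $dd^c=\ddb$. We have $\iota_Y\omega=2d^c\Phi$, hence $\mathcal L_Y\omega=2\omega$. The tensor $\mathcal L_YJ$ is given by $\db X$, so $|\mathcal L_YJ|\leq C|\Phi_{jk}|$. Therefore
$$\mathcal L_Yd^c\psi=d^c(Y\psi)+\gamma,\qquad|\gamma|\leq C|\Phi_{jk}||\nabla\psi|.$$
By (\ref{psi}), (\ref{signs}) and claim \ref{cl1}, $\int|\gamma|\leq Ca\sqrt\kappa$. Applying $d$, we get $\mathcal L_YE=\ddb(Y\psi)+d\gamma$. By Stokes' theorem,
$$\Big|\int\chi\,d\gamma\wedge E\wedge\omega^{n-2}\Big|=\Big|\int d\chi\wedge\gamma\wedge E\wedge\omega^{n-2}\Big|\leq Ca^2\sqrt\kappa .$$
Finally, $\int\mathcal L_Y(\chi E^2\wedge\omega^{n-2})=0$ and $Y\chi=2\chi'|X|^2$. Hence
$$\frac1{(n-2)!}\int\chi\,\mathcal L_YE\wedge E\wedge\omega^{n-2}=\int\big((n-2)\chi+\chi'|X|^2\big)|E|^2dV.$$
The left side is $\mathcal B(Y\psi,\psi)+O(a^2\sqrt\kappa)$. Subtracting $\mathcal B(\psi,\psi)$ proves the claim.
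\end{proof}

Let $\tilde\chi(t)=\int_t^\infty\chi\geq0$. Then $\Delta\tilde\chi(\Phi)=-(n\chi+\chi'|X|^2)$. Since $|E|^2$ is subharmonic,
$$\int\big(n\chi+\chi'|X|^2\big)|E|^2dV=-\int\tilde\chi(\Phi)\,\Delta|E|^2dV\leq0.$$
Combining this with claims \ref{cl2} and \ref{cl3}, we obtain
$$\int\chi|E|^2\leq-\int\big((n-1)\chi+\chi'|X|^2\big)|E|^2\leq C(a\kappa+a^2\sqrt\kappa).$$
Note that $\chi=1$ on $B(p,s/2)$. Take $\theta=s/4$. By lemma \ref{lm1},
$$\sup_{B(p,\theta)}|E|\leq C\sqrt{a\kappa}+Ca\kappa^{1/4}\leq\Big(\frac18+C\kappa^{1/4}\Big)a+C\kappa.$$
As $\kappa\to0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm2}]
We return to the original metric. Let $R_k=\theta^{-k}$, and write $h_k,E_k,\kappa_k$ for the objects belonging to $R_k$. Put $a_k=\sup_{B(p,R_k)}|E_k|$. Throughout, $k\geq k_0$ with $k_0$ large.

The function $h_k-h_{k+1}$ is harmonic on $B(p,8R_k)$, and $0\leq h_k-h_{k+1}\leq w_{R_{k+1}}$. By lemmas \ref{lm1} and \ref{lm4},
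\begin{equation}\label{diff}
R_k^{-2}|h_k-h_{k+1}|+|E_k-E_{k+1}|\leq C\kappa_{k+1}\quad\text{on }B(p,R_k).
\end{equation}
Proposition \ref{prop3} at scale $R_{k+1}$ now gives $a_k\leq\frac14a_{k+1}+C\kappa_{k+1}$. Since $a_k\to0$ and $\sum\kappa_k<\infty$, summing this inequality shows that
$$\sum a_k<\infty.$$

Let $\eta_k=a_k+\kappa_k+2^{-k}$ and $H_k=h_k+C_1\eta_kR_k^2$. On $B(p,R_k)$ we have $\ddb H_k\geq(1-a_k)\omega$ and $|\partial H_k|^2\leq h_k+C\kappa_kR_k^2$. Fix $C_1$ so large that the last bound implies $|\partial H_k|^2<(1-a_k)H_k$. Then $H_k>0$, and $\log H_k$ is strictly plurisubharmonic on $B(p,R_k)$.

It remains to glue these functions. On $\{R_{k-1}/4\leq r<R_k\}$ we have $\log H_k=\log\rho+o(1)$. On the shell $S_k=\{R_k/4<r<R_k\}$, (\ref{diff}) gives
$$|\log H_{k+1}-\log H_k|\leq\epsilon_k:=C(\eta_k+\eta_{k+1}),\qquad\sum\epsilon_k<\infty.$$
Put $s_k=1-2\sum_{j\geq k}\epsilon_j\in[\frac12,1)$ and $t_k=\log(R_k^2/4)$. Choose affine functions $\ell_k$ of slope $s_k$ with $\ell_{k+1}(t_k)=\ell_k(t_k)$, and let $u_k=\ell_k(\log H_k)$. On $S_k$,
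$$u_{k+1}-u_k=2\epsilon_k(\log H_k-t_k)+s_{k+1}(\log H_{k+1}-\log H_k).$$
Since $\log4>1$, this is greater than $\epsilon_k$ near $\{r=R_k\}$ and less than $-\epsilon_k$ near $\{r=R_k/4\}$.

On $S_k$, let $\Psi$ be the regularized maximum of $u_k$ and $u_{k+1}$, with parameter $\epsilon_k/4$ (\cite{D}, I.5.18). Let $\Psi=u_{k_0}$ on $\{r\leq R_{k_0}/4\}$, and $\Psi=u_k$ on $\{R_{k-1}\leq r\leq R_k/4\}$ for $k>k_0$. Then $\Psi$ is smooth and strictly plurisubharmonic. Moreover, $\Psi=\lambda(\log\rho)+o(1)$ with $\lambda=\sup_{k\geq k_0}\ell_k$. This function is convex, and its slopes $s_k$ increase to $1$.
\end{proof}

\section{\bf{Blow-down limits and functions of polynomial growth}}

Let $R_i\to\infty$ be any sequence, and let $\varphi_i=\varphi_{R_i}$. Denote by $\omega_i,\rho_i,h_i$ the pullbacks to $\BB$ of $R_i^{-2}\omega$, $R_i^{-2}\rho$, $R_i^{-2}h_{R_i}$. By lemmas \ref{lm2} and \ref{lm4}, after passing to a subsequence, $\rho_i$ and $h_i$ converge uniformly to a continuous function $\rho_\infty$ with
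\begin{equation}\label{rhoinf}
A^{-2}|z|^2\leq\rho_\infty\leq|z|^{2\alpha}.
\end{equation}

\begin{prop}\label{prop4}
There are holomorphic coordinates $\zeta_1,\dots,\zeta_n$ centered at $0$, and numbers $1\leq d_1\leq\dots\leq d_n\leq1/\alpha$, such that near $0$,
\begin{equation}\label{weights}
c\sum|\zeta_j|^{2/d_j}\leq\rho_\infty\leq C\sum|\zeta_j|^{2/d_j}.
\end{equation}
Moreover, $\nu=(d_1\cdots d_n)^{-1}$.
\end{prop}
\begin{proof}
Let $X_i=\nabla^{1,0}h_i$, taken with respect to $\omega_i$. We use the Euclidean norms on $\BB$. By lemma \ref{lm4}, (\ref{qh}), (\ref{chart}) and (\ref{compare}), the $X_i$ are uniformly bounded, $\db X_i\to0$ in $L^2$, the $dh_i$ are bounded in $L^2$, and $X_ih_i-h_i\to0$ in $L^1$. So the $X_i$ are bounded in $W^{1,2}_{loc}$, and a subsequence converges in $L^2_{loc}$ to a holomorphic vector field $Z$. Also $dh_i\to d\rho_\infty$ weakly in $L^2$. Passing to the limit, $Z\rho_\infty=\rho_\infty$. As $\rho_\infty$ is real and continuous, the local complex flow $\sigma_t$ of $Z$ satisfies
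\begin{equation}\label{homog}
\rho_\infty(\sigma_t(z))=e^{2\operatorname{Re}t}\rho_\infty(z).
\end{equation}

The set $W=\{\rho_\infty<A^{-2}/4\}$ lies in $\frac12\BB$. By (\ref{rhoinf}) and (\ref{homog}), $\sigma_t$ is defined on $W$ for $\operatorname{Re}t\leq0$. It maps $W$ into itself, fixes $0$, and contracts $W$ to $0$ as $\operatorname{Re}t\to-\infty$. So $W$ is a bounded domain, and the $\sigma_t$ with $t$ imaginary form a group of automorphisms fixing $0$. By Cartan's theorems, the closure of this group is a compact torus, which acts linearly in suitable coordinates near $0$. Hence $Z=\sum d_j\zeta_j\frac{\partial}{\partial\zeta_j}$ with real $d_j$. The contraction forces $d_j>0$. Now (\ref{homog}) gives (\ref{weights}), and comparison with (\ref{rhoinf}) gives $1\leq d_j\leq1/\alpha$.

By lemma \ref{lm4}, $(\ddb h_i)^n=(1+o(1))\omega_i^n$. The Monge-Amp\`ere operator is continuous under uniform convergence of plurisubharmonic functions. So $\omega_i^n\to(\ddb\rho_\infty)^n$ weakly, and for small $t>0$,
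$$\int_{\{\rho_\infty<t\}}(\ddb\rho_\infty)^n=\nu\,(2\pi t)^n.$$
By theorem \ref{thm2}, $\Psi\circ\varphi_i-\lambda(\log R_i^2)\to\log\rho_\infty$ locally uniformly away from $0$. Thus $\log\rho_\infty$ is plurisubharmonic. The last display says that the generalized Lelong number of the current $1$ with respect to the weight $\frac12\log\rho_\infty$ is $\nu$ (\cite{D}, III.5). By (\ref{weights}) and Demailly's comparison theorem (\cite{D}, III.7), this number is the same for the weight $\log\max|\zeta_j|^{1/d_j}$. For that weight it equals $(d_1\cdots d_n)^{-1}$.
\end{proof}

We call $\bd=(d_1,\dots,d_n)$ the \emph{weights} of the (sub)sequence $R_i$. At this stage they might depend on the sequence. Let
$$\gamma_1(\bd)\leq\gamma_2(\bd)\leq\cdots$$
be the numbers $\sum m_jd_j$, $m\in\mathbb{Z}_{\geq0}^n$, listed with multiplicity. For a holomorphic germ $u$ at $0$, let $\ord u$ be the least value of $\sum m_jd_j$ over the monomials $\zeta^m$ occurring in $u$. By (\ref{weights}), $\ord u\geq b$ if and only if $|u|\leq C\rho_\infty^{b/2}$ near $0$.

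Each $\OO_d(M)$ is finite dimensional, since it consists of harmonic functions of polynomial growth \cite{CM}. In particular, only finitely many degrees occur in any bounded interval.

\begin{prop}\label{prop5}
Let $R_i\to\infty$ have weights $\bd$. After passing to a subsequence, there are holomorphic maps $F_i=(f_{i1},\dots,f_{in}):M\to\C^n$ and neighborhoods $W_1,W_2$ of $0$ in $\C^n$ such that:
\begin{enumerate}
\item $\deg f_{ij}\leq d_j$;
\item $F_i$ is injective on $\varphi_i(W_1)$, and $F_i(M)\supset W_2$;
\item $F_i(x)\to0$ for every $x\in M$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $j$. Choose $\epsilon>0$ so that no degree lies in $(d_j,d_j+2\epsilon]$. Choose $s_0>0$ so that $\zeta$ is defined on $4As_0\BB\subset\BB$. In this proof, $C$ may depend on these choices, but not on $i$.

Put $\Psi_i=\Psi-\lambda(\log(s_0^2R_i^2))$. By theorem \ref{thm2} and the maximum principle, for each fixed $s>0$,
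\begin{equation}\label{psii}
\sup_{B(p,sR_i)}\Psi_i\leq2\log\frac s{s_0}+o(1),\qquad\inf_{M\setminus B(p,sR_i)}\Psi_i\geq2\log\frac s{s_0}-o(1).
\end{equation}
So for large $i$,
$$B(p,s_0R_i)\subset\{\Psi_i<1\},\qquad\{\Psi_i\leq2\}\subset B(p,3s_0R_i)\subset\varphi_i(3As_0\BB).$$
Take a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $u_i=\chi(\Psi_i)\,\zeta_j\circ\varphi_i^{-1}$, extended by zero, is a smooth compactly supported function on $M$. Consider the weight
$$\Theta_i=(n+d_j+\epsilon)\Psi_i+\epsilon\log(1+e^{\Psi_i}).$$
On $\{1\leq\Psi_i\leq2\}$ we have $\Theta_i\geq0$ and $\ddb\Theta_i\geq c\sqrt{-1}\partial\Psi_i\wedge\db\Psi_i$. Proposition \ref{prop1} gives $v_i$ with
\begin{equation}\label{vi}
\db v_i=\db u_i,\qquad\int_M|v_i|^2e^{-\Theta_i}dV\leq CR_i^{2n}.
\end{equation}
Set $f_{ij}=u_i-v_i$, which is holomorphic.

For fixed $i$, $\Theta_i\leq(n+d_j+2\epsilon)\log(1+\rho)+C_i$, because $\lambda$ has slope at most $1$. So $\int_{B(p,R)}|f_{ij}|^2\leq C_iR^{2(n+d_j+2\epsilon)}$ for large $R$. The mean value inequality gives $\deg f_{ij}\leq d_j+2\epsilon$. By the choice of $\epsilon$, this proves (1).

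On $B(p,s_0R_i)$ the function $v_i$ is holomorphic. For $s\leq s_0/2$, the mean value inequality, (\ref{psii}) and (\ref{vi}) give
$$\limsup_{i\to\infty}\sup_{B(p,sR_i)}|v_i|^2\leq Cs^{-2n}\limsup_{i\to\infty}\sup_{B(p,2sR_i)}e^{\Theta_i}\leq Cs^{2(d_j+\epsilon)},$$
with $C$ independent of $s$. Hence a subsequence of $v_i\circ\varphi_i$ converges near $0$ to a holomorphic function of order greater than $d_j$.

Doing this for each $j$, we find that $F_i\circ\varphi_i$ converges uniformly near $0$ to a map $F_\infty$, whose $j$-th component is $\zeta_j$ plus a germ of order greater than $d_j$. The linear part of such a germ involves only those $\zeta_l$ with $d_l>d_j$. So $F_\infty(0)=0$ and $dF_\infty(0)$ is invertible. This gives (2) for large $i$. Finally, $\varphi_i^{-1}(x)\to0$ for each $x\in M$ by (\ref{chart2}), and (3) follows.
\end{proof}

By (2), the monomials in $f_{i1},\dots,f_{in}$ are linearly independent. In particular, $\OO_P(M)$ is infinite dimensional. Define $\delta_1\leq\delta_2\leq\cdots$ by
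$$\dim\OO_d(M)=\#\{l:\delta_l\leq d\}\quad\text{for all }d\geq0.$$
Then $\delta_l\to\infty$, and by (1), the weights of every sequence satisfy
\begin{equation}\label{upper}
\delta_l\leq\gamma_l(\bd)\quad\text{for all }l.
\end{equation}
Without the three circle theorem, the opposite inequality is not clear for a given sequence. We obtain it by choosing the scales.

\begin{prop}\label{prop6}
For every $N$ there is a sequence $R_i\to\infty$ whose weights satisfy $\gamma_l(\bd)=\delta_l$ for all $l\leq N$.
\end{prop}
\begin{proof}
Let $D=\delta_1+\dots+\delta_N$. By (\ref{upper}), it suffices to achieve $\sum_{l\leq N}\gamma_l(\bd)\leq D$.

Take linearly independent $e_1,\dots,e_N\in\OO_P(M)$ with $\deg e_l=\delta_l$, and let $V$ be their span. Put $\|f\|_R=\sup_{B(p,R)}|f|$. Let $m(R)$ be the Lebesgue measure of $\{f\in V:\|f\|_R\leq1\}$ in this basis. It is positive and continuous in $R$. The set contains the polydisc with radii $(N\|e_l\|_R)^{-1}$, so $m(R)\geq R^{-2D-o(1)}$. Thus for each $i$, the function $m(R)R^{2D+1/i}$ tends to infinity. Choose $R_i\geq i$ at which it attains its maximum over $[1,R_i]$. Then
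\begin{equation}\label{record}
m(sR_i)\leq s^{-2D-1/i}\,m(R_i)\qquad\text{for }R_i^{-1}\leq s\leq1.
\end{equation}
Pass to a subsequence with weights $\bd$.

Choose an Auerbach basis $e_{i1},\dots,e_{iN}$ of $(V,\|\cdot\|_{R_i})$, so that
$$\max_l|c_l|\leq\Big\|\sum c_le_{il}\Big\|_{R_i}\leq\sum|c_l|.$$
By (\ref{record}), the set $K_i(s)=\{c\in\C^N:\|\sum c_le_{il}\|_{sR_i}\leq1\}$ has measure at most $\pi^Ns^{-2D-1/i}$. The functions $e_{il}\circ\varphi_i$ are bounded by $1$. We may assume that they converge locally uniformly on $\BB$ to functions $u_l$. For small $s>0$, let
$$K(s)=\Big\{c\in\C^N:\sup_{\{\rho_\infty\leq4s^2\}}\Big|\sum c_lu_l\Big|<1\Big\}.$$
For large $i$, $B(p,sR_i)\subset\varphi_i(\{\rho_\infty\leq4s^2\})$. So each $c\in K(s)$ lies in $K_i(s)$ for all large $i$. By Fatou's lemma, $K(s)$ has measure at most $\pi^Ns^{-2D}$. In particular, the $u_l$ are linearly independent.

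In their span, the condition $\ord u\geq\gamma_l(\bd)$ defines a subspace of codimension at most $l-1$. So the span has a basis $u_1',\dots,u_N'$ with $\ord u_l'\geq\gamma_l(\bd)$. In this basis, $K(s)$ contains a polydisc with radii $cs^{-\gamma_l(\bd)}$, where $c>0$ is independent of $s$. Letting $s\to0$, we conclude that $\sum_{l\leq N}\gamma_l(\bd)\leq D$.
\end{proof}

\section{\bf{Proof of the main theorem}}

Let $\bd^N$ be the weights given by proposition \ref{prop6}. Fix $N_0$ with $\delta_{N_0}>1/\alpha$.

\begin{claim}
$\bd^N=\bd^{N_0}$ for all $N\geq N_0$.
\end{claim}
\begin{proof}
For $N\geq N_0$, the terms $\gamma_l(\bd^N)$ which do not exceed $1/\alpha$ are exactly the terms $\delta_l$ which do not exceed $1/\alpha$. All weights are at most $1/\alpha$, so this finite list determines them. Indeed, once $d_1,\dots,d_{j-1}$ are known, $d_j$ is the least number whose multiplicity in the list exceeds the number of its representations as $\sum_{k<j}m_kd_k$.
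\end{proof}

Write $\bd=\bd^{N_0}$. By the claim, $\delta_l=\gamma_l(\bd)$ for every $l$. In other words,
\begin{equation}\label{count}
\dim\OO_d(M)=\#\Big\{m\in\mathbb{Z}_{\geq0}^n:\sum m_jd_j\leq d\Big\}\quad\text{for all }d\geq0.
\end{equation}
Apply proposition \ref{prop5} to a sequence with weights $\bd$. For each $i$, the monomials $F_i^m$ with $\sum m_jd_j\leq d$ are linearly independent and lie in $\OO_d(M)$. By (\ref{count}), they form a basis. It follows that $\deg f_{ij}=d_j$. Let $F=(f_1,\dots,f_n)$ be one of the maps $F_i$. Then part (2) of theorem \ref{thm1} holds, and part (3) is contained in proposition \ref{prop4}.

It remains to prove that $F$ is a biholomorphism. By the description of $\OO_d(M)$ just obtained, there are polynomial maps $P_i,Q_i:\C^n\to\C^n$ with
$$F_i=P_i\circ F,\qquad F=Q_i\circ F_i.$$
Since $1\leq d_j\leq1/\alpha$, the degree of $P_i$ is at most $1/\alpha$.

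Any two points of $M$ lie in $\varphi_i(W_1)$ for large $i$, and $F_i$ is injective there. So $F$ is injective, and hence it is a biholomorphism onto an open subset of $\C^n$. On this open set $Q_i\circ P_i$ is the identity. Therefore $Q_i\circ P_i$ is the identity on $\C^n$, and $P_i$ is injective.

By proposition \ref{prop5} (3), $P_i\to0$ pointwise on the open set $F(M)$. As the degrees are bounded, the coefficients of $P_i$ tend to zero. Now let $y\in\C^n$ be arbitrary. For large $i$ we have $P_i(y)\in W_2\subset F_i(M)$. So there is $x\in M$ with
$$P_i(y)=F_i(x)=P_i(F(x)).$$
Hence $y=F(x)$, and $F$ is onto. This completes the proof of theorem \ref{thm1}. \qed

\begin{proof}[Proof of corollary \ref{cor1}]
The inequality follows from (\ref{count}), since $d_j\geq1$. Suppose equality holds for an integer $d\geq1$. Then every $m$ with $\sum m_j\leq d$ satisfies $\sum m_jd_j\leq d$. Taking $m_n=d$, we get $d_n=1$. So all $d_j$ equal $1$, and $\nu=1$. By the equality case of the Bishop-Gromov inequality, $M$ is isometric to Euclidean space. As the complex structure is parallel, the isometry can be chosen holomorphic.
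\end{proof}

\end{document}
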